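# Representation of quadratic forms by quadratic forms in codimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ and $B$ be positive definite integral symmetric matrices of sizes $n$ and $m$. We prove that if $n\ge m+4$, the number of integral solutions of $X^TAX=B$ is asymptotic to Siegel's product of local densities as $\min B\to\infty$, with a power saving. No assumption is made on primitivity, on $\det B$, or on the other successive minima. In particular, the local–global theorem of Hsia, Kitaoka and Kneser holds with $2m+3$ replaced by $m+4$, and this is best possible for every $m$. The asymptotic formula holds over every totally real field. The main new ingredient is that the saturation of a random representation has large minimum. This reduces the problem to a theorem of Einsiedler, Lindenstrauss, Mohammadi and Wieser on primitive representations.

## 1. Introduction

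### 1.1. The problem and previous results

Let $m<n$. Let $\mathcal N(A,B)$ be the number of integral $n\times m$ matrices $X$ with $X^TAX=B$, and let $\min B$ be the least value of $x^TBx$ on $\mathbb Z^m\setminus\{0\}$. A classical problem is to decide for which $m,n$ the following statement holds.

> $\mathrm{LG}(m,n)$: For every $A$ there is $c(A)$ such that $\mathcal N(A,B)>0$ whenever $X^TAX=B$ is soluble over every $\mathbb Z_p$ and $\min B\ge c(A)$.

Tartakowsky proved $\mathrm{LG}(1,n)$ for $n\ge5$. Hsia, Kitaoka and Kneser [HKK] proved $\mathrm{LG}(m,n)$ for $n\ge 2m+3$. Kitaoka [K1, K2, K3] gave counterexamples with $n=m+3$ and asked for the true threshold. Jöchner [J] proved $\mathrm{LG}(2,6)$.

Ellenberg and Venkatesh [EV] reached $n\ge m+5$ for squarefree $\det B$, and Schulze-Pillot [SP] weakened that hypothesis. Einsiedler, Lindenstrauss, Mohammadi and Wieser [ELMW] then proved an asymptotic formula for *primitive* representations for all $n\ge m+3$. See [KWY] for primitive representations with $(m,n)=(2,4)$.

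These results do not settle $\mathrm{LG}(m,n)$, because in small codimension all local representations of $B$ may be highly imprimitive. Combined with Kitaoka's work, they give the best previously known range [ELMW, §1.2]:
$$m=2,\ n\ge6;\qquad 3\le m\le5,\ n\ge 2m+1;\qquad m\ge6,\ n\ge 2m .$$
The authors of [ELMW] remark that it is unclear in which codimensions the principle should be expected, and ask about $(m,n)=(4,8)$.

An asymptotic formula for $\mathcal N(A,B)$ was proved by Raghavan [R] for $n\ge2m+3$ when the successive minima of $B$ are comparable, and by Kitaoka [K1] for $m=2$, $n\ge7$. Dietmann and Harvey [DH] proved it for
$$n>(2\gamma+m(m-1))\big(\tfrac12m(m+1)+1\big),$$
where $\gamma=\sum_i\log B_{ii}/\log B_{11}$ for Minkowski-reduced $B$.

We show that both problems have the same threshold, $n\ge m+4$.

### 1.2. Results

Let $F$ be a totally real field of degree $g$ with ring of integers $\mathcal O$. A *lattice* is a finitely generated $\mathcal O$-module spanning a totally positive definite quadratic space. We write $(\,,)$ for the bilinear form and $Q(x)=(x,x)$. A lattice $L$ is *integral* if $(L,L)\subset\mathcal O$. The case where only $Q(L)\subset\mathcal O$ reduces to this by doubling the forms.

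Let $D(L)$ be the norm of the discriminant ideal of $L$. Put
$$\min M=\min_{0\ne x\in M}\operatorname{Nm}Q(x),\qquad \mu(M)=\min_{0\ne x\in M}\operatorname{Tr}Q(x).$$
The inequality of the means and the unit theorem give $\mu(M)^g\asymp\min M$. Throughout, implied constants depend only on $n$ and $F$, and on $\varepsilon$ where it occurs.

Let $r(M,L)$ be the number of isometric embeddings $x:M\to L$. Let $r^*(M,L)$ count the primitive ones, that is, those with $L\cap F\,x(M)=x(M)$. Write $r(M,\operatorname{gen}L)$ and $r^*(M,\operatorname{gen}L)$ for the averages over the classes $L'$ in the genus of $L$, with weights proportional to $1/|\operatorname{Aut}L'|$. We say that $M$ is *locally represented* by $L$ if $M_{\mathfrak p}$ embeds isometrically in $L_{\mathfrak p}$ for every prime $\mathfrak p$.

**Theorem 1.** *There are $C,\delta>0$, depending only on $n$ and $g$, with the following property. Let $M$ and $L$ be integral lattices of ranks $m$ and $n\ge m+4$, with $M$ locally represented by $L$. Then $r(M,\operatorname{gen}L)>0$ and*
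$$r(M,L)=r(M,\operatorname{gen}L)\Big(1+O\big(D(L)^C(\min M)^{-\delta}\big)\Big).$$

For $F=\mathbb Q$, with Siegel's local densities as in [DH], this reads
$$\mathcal N(A,B)=\alpha_\infty(A,B)\prod_p\alpha_p(A,B)\cdot\Big(1+O_n\big((\det A)^C(\min B)^{-\delta}\big)\Big).$$

**Corollary 2.** *For $1\le m<n$, the statement $\mathrm{LG}(m,n)$ holds if and only if $n\ge m+4$. In that case one can take $c(A)\ll(\det A)^{C/\delta}$.*

**Corollary 3.** *Every positive definite quadratic form in $m$ variables with integral matrix, whose minimum is large enough in terms of $m$, is a sum of $m+4$ squares of integral linear forms.*

To state the main new ingredient, put $U=FM$. A representation $x:M\to L$ extends linearly to $U$. It is a primitive representation of exactly one lattice on $U$, its *saturation* $P=x^{-1}(L)\supset M$. Hence
$$r(M,L)=\sum_{P\supset M}r^*(P,L),\tag{1}$$
where $P$ runs over the finitely many integral lattices on $U$ containing $M$. The same holds for genus averages. So, for locally represented $M$,
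$$\omega(P)=\frac{r^*(P,\operatorname{gen}L)}{r(M,\operatorname{gen}L)}$$
is a probability distribution on these lattices $P$.

**Theorem 4.** *Under the hypotheses of Theorem 1, put $N=gm$. For all $T\ge1$,*
$$\sum_{P:\ \mu(P)\le T}\omega(P)\ll T^{N+1}\mu(M)^{-1/(5N)} .$$

The implied constant does not depend on $L$. In particular, $M$ lies in a lattice $P$ of rank $m$ that is locally *primitively* represented by $L$ and has $\min P\gg(\min M)^{1/(5N(N+1))}$. The idea of passing to such an overlattice is Kitaoka's [K2, K3]. Theorem 4 proves his assertion $\mathrm R_{m,n}$ (also stated in [SP]) for all $n\ge m+4$. Its proof does not use [ELMW].

### 1.3. Method

We bound the expected number of short vectors in $P$. By Siegel's formula the localizations $P_{\mathfrak p}$ are independent, but we never evaluate a local density. Instead we fix a local representation on a hyperplane of $U$. What remains is a random point on a quadric in $n-m+1\ge5$ variables.

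Two estimates for such quadrics (§4) show that the possible vectors of $P$ lie in a few non-integral lattices (§5). For each of these lattices, the probability that a given vector lies in $P$ is small, and it is also small enough to offset the number of lattice points in a ball.

In codimension four this second bound has no room to spare. The final saving comes from the integrality of $P$: its vectors lie on spheres of integral squared radius, and these contain only a small fraction of the points in the ball (§3).

## 2. Quoted results, and the deduction of Theorem 1

Apart from standard facts on quadratic forms [O] and reduction theory, Theorems 1 and 4 rest on two quoted results.

Fix bases of $U$ and of $V=FL$. The set $X_{\mathfrak p}$ of isometric embeddings $U_{\mathfrak p}\to V_{\mathfrak p}$ is a smooth fibre of the Gram matrix map $\operatorname{Mat}_{n\times m}(F_{\mathfrak p})\to\operatorname{Sym}_m(F_{\mathfrak p})$. Let $\nu_{\mathfrak p}$ be the measure on this fibre obtained as the quotient of the standard Haar measures.

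**Siegel's formula** ([S]; see [W] for the formulation with measures). *Let $n\ge m+4$. There is $\kappa>0$, independent of the lattice $P$ on $U$, such that*
$$r(P,\operatorname{gen}L)=\kappa\prod_{\mathfrak p}\nu_{\mathfrak p}\{x\in X_{\mathfrak p}:xP_{\mathfrak p}\subset L_{\mathfrak p}\}.\tag{2}$$
*The product converges absolutely, and is positive if $P$ is locally represented by $L$.*

**Primitive representations** ([ELMW, Theorem 2.1]). *There is $C>1$, depending only on $n$ and $g$, with the following property. If $P$ has rank at most $n-3$ and is locally primitively represented by the integral lattice $L$ of rank $n$, then*
$$\left|\frac{r^*(P,L)}{r^*(P,\operatorname{gen}L)}-1\right|\ll D(L)^C(\min P)^{-1/C}.\tag{3}$$

*Proof of Theorem 1, assuming Theorem 4.* If $\omega(P)=0$, then $r^*(P,L)=0$. If $\omega(P)>0$, then $P$ is locally primitively represented and (3) applies. So (1) gives, for any $T\ge1$,
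$$\begin{aligned}\left|\frac{r(M,L)}{r(M,\operatorname{gen}L)}-1\right|&\ll D(L)^C\sum_P\omega(P)\,\mu(P)^{-g/C}\\&\ll D(L)^C\Big(T^{-g/C}+T^{N+1}\mu(M)^{-1/(5N)}\Big).\end{aligned}$$
Take $T=\mu(M)^{1/(10N(N+1))}$. ∎

## 3. Points of a non-integral lattice on spheres

For a global or local lattice $\Lambda$ with dual lattice $\Lambda^\#$, put
$$\Delta(\Lambda)=[\Lambda:\Lambda\cap\Lambda^\#].$$
This equals $1$ when $\Lambda$ is integral. For global lattices, $\Delta(\Lambda)=\prod_{\mathfrak p}\Delta(\Lambda_{\mathfrak p})$.

Regard $U$ as a $\mathbb Q$-space of dimension $N$ with the Euclidean norm $\|v\|^2=\operatorname{Tr}Q(v)$. Put
$$\theta=1-1/N .$$

**Lemma 5.** *Let $\Lambda$ be a lattice on $U$ and let $T\ge1$. Then*
$$\#\{v\in\Lambda:\ \|v\|^2\in\mathbb Z,\ 0<\|v\|^2\le T\}\ll T^{(N+1)/2}\Delta(\Lambda)^{\theta/2}.$$

*Proof.* Let $\Lambda'$ be a subgroup of $\Lambda$, and let $\Lambda'^*$ be its dual in $\mathbb Q\Lambda'$ for the trace form. Since $\Lambda'\cap\Lambda^\#\subset\Lambda'^*$, the Gram determinant of $\Lambda'$ satisfies
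$$\det\Lambda'=\frac{[\Lambda'^*:\Lambda'\cap\Lambda'^*]}{[\Lambda':\Lambda'\cap\Lambda'^*]}\ge\Delta(\Lambda)^{-1}.$$

Take a Minkowski-reduced $\mathbb Z$-basis $b_1,\dots,b_N$ of $\Lambda$, and put $H_i=\max(1,\sqrt T/\|b_i\|)$. Then $H_1\ge\dots\ge H_N$. Hadamard's inequality, applied to the span of those $b_i$ with $H_i>1$, gives
$$H_1\cdots H_N\le T^{N/2}\Delta(\Lambda)^{1/2}.$$

If $v=\sum t_ib_i$ has $\|v\|^2\le T$, then $t_i\ll H_i$. Given $t_2,\dots,t_N$ and the integer $\|v\|^2$, there are at most two values of $t_1$. So the count is $\ll TH_2\cdots H_N\le T(H_1\cdots H_N)^\theta$. ∎

## 4. Two estimates on a local quadric

In §§4–5, $E=F_{\mathfrak p}$ has ring of integers $\mathfrak o$, uniformizer $\varpi$, and residue field of order $q$. We normalize $|\varpi|=q^{-1}$ and $\operatorname{vol}\mathfrak o=1$. Implied constants do not depend on $\mathfrak p$.

For an $s\times s$ matrix $G$ over $E$, let $\Delta(G)$ be the largest absolute value of a minor of $G$ of any size, the empty minor being $1$. By the Smith normal form,
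$$\Delta(G)=[\mathfrak o^s:\{z\in\mathfrak o^s:Gz\in\mathfrak o^s\}].$$
So $\Delta(G)$ depends only on $G$ modulo $\mathfrak o$. It equals $\Delta(\Lambda)$ if $G$ is the Gram matrix of any finite generating family of $\Lambda$. By the Cauchy–Binet formula, $\Delta(R^TGR)\le\Delta(G)$ for every matrix $R$ over $\mathfrak o$.

Let $W$ be a nondegenerate quadratic space over $E$ of dimension $d$, with $5\le d\le n$. Let $K$ be an integral lattice on $W$, let $c\in E^\times$, and put
$$Z=\{y\in W:Q(y)=c\}.$$
Let $\sigma=|dy/dQ|$, regarded as a measure on $W$ supported on $Z$. In any linear coordinates it is a constant multiple of $dy_2\cdots dy_d/|\partial Q/\partial y_1|$, wherever this derivative is nonzero.

Fix a coset $\Omega$ of $K$ that meets $Z$, and an integer $k\ge1$. For $y\in Z\cap\Omega$ put
$$\pi(y)=\frac{\sigma(y+\varpi^kK)}{\sigma(\Omega)}.$$

**Lemma 6.** *For every $y\in Z\cap\Omega$ we have $\pi(y)\le2q^{-k/2}$.*

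*Proof.* We fibre $Z$ into parabolas, which are orbits of Eichler transformations.

Since $d\ge5$, there is a primitive isotropic vector $u\in K$. The hyperplane section $Z\cap u^\perp$ has measure zero. Split the rest of $Z$ into $Z_0$ and $Z_1$, where $Z_e$ consists of the $y'$ with $\operatorname{ord}(2(y',u))\equiv e\pmod 2$. It suffices to prove, for each $e$, that
$$\sigma\big(Z_e\cap(y+\varpi^kK)\big)\le2q^{-k/2}\,\sigma(Z_e\cap\Omega).\tag{4}$$

The space $u^\perp/Eu$ is nondegenerate of dimension at least $3$, so it represents all square classes with at most one exception. Hence there is $z\in u^\perp$ with $Q(z)\ne0$ and $\operatorname{ord}Q(z)\equiv e\pmod2$. Let $\Pi=Eu+Ez$. After scaling $z$ and adding a multiple of $u$, we may assume that $u,z$ is a basis of $K\cap\Pi$.

Write points of $W$ as $\xi u+tz+w$, with $w$ in a fixed complement of $\Pi$. On $Z_e$, the measure $\sigma$ is proportional to $dt\,dw/|2(w,u)|$. By Fubini's theorem it suffices to prove (4) within each translate of $\Pi$, for the measure $dt$. We may assume that the translate contains a point $y^*\in Z_e\cap(y+\varpi^kK)$. Its intersection with $Z$ then consists of the points
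$$y^*+tz+f(t)u,\qquad f(t)=-\frac{Q(z)t^2+2(y^*,z)t}{2(y^*,u)}=\alpha t^2+\gamma t .$$
By our choice of $z$, $\operatorname{ord}\alpha$ is even. Put
$$A_j=\{t\in E:\ |t|\le q^{-j},\ |f(t)|\le q^{-j}\}.$$
We must show that $\operatorname{vol}A_k\le2q^{-k/2}\operatorname{vol}A_0$.

Let $s=\min(1,|\alpha|^{-1/2},|\gamma|^{-1})$, omitting the last term if $\gamma=0$. This is an integral power of $q$, and $A_0$ contains the ball $|t|\le s$. So $\operatorname{vol}A_0\ge s$.

Let $t\in A_k$, and let $\rho$ be its distance to the nearer of the roots $0$ and $-\gamma/\alpha$ of $f$. Its distance to the other root is at least $\max(\rho,|\gamma/\alpha|)$. Therefore $\rho$, $|\alpha|\rho^2$ and $|\gamma|\rho$ are all at most $q^{-k}$, and so $\rho\le q^{-k/2}s$. Thus $A_k$ lies in two balls, each of volume at most $q^{-k/2}s$. ∎

Now put
$$S=\{y\in Z\cap\Omega:\ (y,K)\subset\varpi^k\mathfrak o\}.$$
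For $S'\subset S$, let $\Delta_k(S')$ be the supremum of $\Delta(G)$ over all finite matrices of the form
$$G=\Big(\varpi^{-2k}\big(c-(y^{(i)},y^{(j)})\big)\Big)_{i,j},\qquad y^{(i)}\in S'.\tag{5}$$

**Lemma 7.** *The set $S$ has a partition into $O((k+1)^d)$ parts such that, for each part $S'$ and each $y\in S'$,*
$$\pi(y)\ll\Delta_k(S')^{-1/2}.$$

*Proof.* **Step 1: the partition.** There is a lattice $K'$ with an orthogonal basis and $2K\subset K'\subset K$. Indeed, $K$ is an orthogonal sum of lattices of rank at most $2$. In a binary summand $J$, take $z$ with $|Q(z)|$ maximal. Then $2(J,J)\subset Q(z)\mathfrak o$, so $2J\subset\mathfrak oz\perp(J\cap z^\perp)$.

Use coordinates in which $K'=\mathfrak o^d$ and $Q(y)=\sum a_iy_i^2$. Then $0<|a_i|\le1$, and $|a_iy_i|\le q^{-k}$ for $y\in S$. Partition $S$ according to the class of $y$ modulo $K'$ and the numbers
$$r_i=\min\big(1,\max(q^{-k},|y_i|)\big)\qquad(1\le i\le d).$$
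There are at most $|2|^{-d}(k+1)^d$ parts.

Fix a part $S'$ and any point $y\in S'$. Then $S'\subset y+R$, where $R=\{w:|w_i|\le r_i\text{ for all }i\}$. Put
$$\beta_i=\max(1,q^{2k}|a_iy_i|r_i).$$
We have
$$\beta_i\le q^kr_i,\qquad q^{2k}|a_i|r_i^2\le\beta_i .\tag{6}$$
The first inequality follows from $|a_iy_i|\le q^{-k}\le r_i$. For the second, either $r_i\le|y_i|$ or $r_i=q^{-k}$, and both cases are immediate. Number the coordinates so that $\beta:=\beta_1=\max_i\beta_i$.

**Step 2: an upper bound for $\Delta_k(S')$.** On $\mathfrak o\oplus R$ consider the bilinear form
$$\big((t,w),(t',w')\big)\mapsto-\varpi^{-2k}\big(t(y,w')+t'(y,w)+(w,w')\big).$$
Since $Q(y)=c$, the matrix (5) is the Gram matrix of the vectors $(1,y^{(i)}-y)$ for this form.

Index the obvious basis of $\mathfrak o\oplus R$ by $0,\dots,d$, and put $\beta_0=\beta$. The Gram matrix of this basis has nonzero entries only in positions $(0,i)$, $(i,0)$ and $(i,i)$ with $i\ge1$. These have absolute value at most $\beta_i$. So every $(i,j)$ entry is bounded by $\sqrt{\beta_i\beta_j}$, and every minor by $\beta_0\beta_1\cdots\beta_d$. Hence
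$$\Delta_k(S')^{1/2}\le\beta\prod_{i=2}^d\beta_i^{1/2}.\tag{7}$$

If $\beta\le|2|^{-1}$, this is $O(1)$, and we are done because $\pi(y)\le1$. So assume $\beta=q^b>|2|^{-1}$. By (6), $1\le b\le k$ and $r_1>q^{-k}/|2|$. In particular $|y_1|\ge r_1$.

**Step 3: the small ball.** Normalize $\sigma$ to be $dy'_2\cdots dy'_d/|a_1y'_1|$ at the point $y'$. On $y+\varpi^kK$ we have $|y'_i-y_i|\le q^{-k}/|2|$ for all $i$, and hence $|y'_1|=|y_1|$. The projection of $Z$ to the last $d-1$ coordinates is at most two-to-one. So
$$\sigma(y+\varpi^kK)\ll\frac{q^{-k(d-1)}}{|a_1y_1|}.\tag{8}$$

**Step 4: a large lattice of displacements.** Put
$$\eta=|a_1y_1|r_1=q^{b-2k},\qquad h=\lceil b/2\rceil,\qquad\rho=q^{h-k}\le1,$$
and let $I=\{i\ge2:r_i<\rho\}$. For $w=(w_2,\dots,w_d)$ define
$$\Phi(w)=\sum_{i=2}^d(2a_iy_iw_i+a_iw_i^2),$$
and let
$$\Gamma_0=\{w:|w_i|\le\max(r_i,\rho)\text{ for }2\le i\le d\}\subset\mathfrak o^{d-1}.$$

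Let $w\in\Gamma_0$. For $i\notin I$, both terms of index $i$ are at most $q^{-2k}\beta_i\le\eta$ in absolute value. For $i\in I$ we have $|y_i|\le r_i\le\rho/q$, so
$$|2a_iy_iw_i|\le\rho^2/q\le\eta,\qquad|a_iw_i^2|\le\rho^2=q^{2h-b}\eta .$$

If $b$ is even, put $\Gamma=\Gamma_0$.

If $b$ is odd, then $\varpi^{2h-2k}\sum_{i\in I}a_iw_i^2$ reduces to a quadratic form in $|I|$ variables over the residue field. A quadratic form in $e$ variables over a finite field vanishes on a subspace of codimension at most $e/2+1$. (This is trivial for $e\le2$. For $e\ge3$, take a zero $u\ne0$ by Chevalley's theorem and apply induction to $u^\perp/\langle u\rangle$.) Let $\Gamma\subset\Gamma_0$ be the preimage of such a subspace, so that $[\Gamma_0:\Gamma]\le q^{|I|/2+1}$.

In both cases, the linear part and the quadratic part of $\Phi$ are each bounded by $\eta$ on $\Gamma$.

We now estimate the volume using (6). For $i\notin I$,
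$$q^kr_i\ge\max(q^h,\beta_i)\ge q^{h/2}\beta_i^{1/2}.$$
For $i\in I$ we have $\beta_i\le q^{h-1}$, so
$$q^k\rho=q^h\ge q^{(h+1)/2}\beta_i^{1/2}.$$
Since $d-1\ge4$, it follows that $q^{k(d-1)}\operatorname{vol}\Gamma_0\ge q^{2h+|I|/2}\prod_{i\ge2}\beta_i^{1/2}$. For either parity of $b$ we conclude that
$$q^{k(d-1)}\operatorname{vol}\Gamma\ge\beta\prod_{i=2}^d\beta_i^{1/2}.\tag{9}$$

**Step 5: lifting to the quadric.** Put
$$\Psi(w)=1-\frac{\Phi(w)}{a_1y_1^2},\qquad\tau=\frac{r_1}{|y_1|}\le1 .$$
On $\Gamma$, the linear and quadratic parts of $\Psi$ are bounded by $\tau$. Call $w\in\Gamma$ *good* if $\Psi(w)=s^2$ for a unit $s$ with $|s-1|\le\tau$. For good $w$, the point $(sy_1,y_2+w_2,\dots,y_d+w_d)$ lies in $Z\cap(y+K')\subset\Omega$.

We claim that the good $w$ make up a proportion $\gg1$ of $\Gamma$. By Hensel's lemma, every $w\in4\varpi\Gamma$ is good. This proves the claim at the finitely many primes of $F$ with $q$ even or $q\le5$.

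Suppose that $q\ge7$ is odd. If $\tau<1$, every $w$ is good. If $\tau=1$, then $w$ is good exactly when $\Psi(w)$ reduces to a nonzero square. For each $w\in\Gamma$, the reduction of $t\mapsto\Psi(tw)$ is a polynomial of degree at most $2$ with constant term $1$. It has at most two zeros, and the sum of the quadratic character over its values is at least $-1$. So it takes a nonzero square value at no fewer than $(q-5)/2$ nonzero residues $t$. Averaging over $w$ shows that the proportion of good points is at least $(q-5)/(2q-2)\ge1/6$.

This proves the claim, and hence
$$\sigma(\Omega)\gg\frac{\operatorname{vol}\Gamma}{|a_1y_1|}.$$
Together with (7), (8) and (9), this gives the lemma. ∎

## 5. A majorant for the local probabilities

Let $M$ and $L$ be as in Theorem 1. The set $\{x\in X_{\mathfrak p}:xM_{\mathfrak p}\subset L_{\mathfrak p}\}$ is nonempty, compact and open. Let $\mathbb P$ be the restriction of $\nu_{\mathfrak p}$ to this set, normalized to have mass $1$. For $v\in U_{\mathfrak p}$ put
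$$\phi_{\mathfrak p}(v)=\mathbb P(xv\in L_{\mathfrak p}).$$
This depends only on $v$ modulo $M_{\mathfrak p}$, and equals $1$ on $M_{\mathfrak p}$.

**Proposition 8.** *For each $k\ge1$ there are numbers $c_\Lambda\ge0$, indexed by the lattices $\Lambda$ with $M_{\mathfrak p}\subset\Lambda\subset\varpi^{-k}M_{\mathfrak p}$, such that*
$$\phi_{\mathfrak p}(v)\le\sum_{\Lambda\ni v}c_\Lambda\qquad\text{for all }v\in\varpi^{-k}M_{\mathfrak p}\setminus\varpi^{1-k}M_{\mathfrak p},$$
*and*
$$\sum_\Lambda c_\Lambda\,\Delta(\Lambda)^{\theta/2}\ll(k+1)^nq^{-k/(2N)}.$$

*Proof.* For a real function $\psi$ on the finite set $\varpi^{-k}M_{\mathfrak p}/M_{\mathfrak p}$, put
$$\|\psi\|_*=\min\Big\{\sum_\Lambda c_\Lambda\Delta(\Lambda)^{\theta/2}:\ c_\Lambda\ge0,\ |\psi|\le\sum_\Lambda c_\Lambda\mathbf 1_\Lambda\Big\}.$$
This is a norm, and it is monotone in $|\psi|$.

Choose a basis $e_1,\dots,e_m$ of $M_{\mathfrak p}$ consisting of vectors of $M$. Since $U$ is definite, every subfamily spans a nondegenerate subspace. Each $v$ in the statement has a coordinate of absolute value $q^k$. It therefore suffices to bound $\|\phi_{\mathfrak p}\mathbf 1_Y\|_*$, where
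$$Y=\{v\in\varpi^{-k}M_{\mathfrak p}:|\lambda(v)|=q^k\}$$
and $\lambda$ is one of the $m$ coordinate functions. We may assume that it is the last one.

**Conditioning on a hyperplane.** Let $U_0=\ker\lambda$. Write $e_m=u_0+f$ with $u_0\in U_0$ and $f\perp U_0$, and put $c=Q(f)\ne0$. Fix the restriction $x_0$ of $x$ to $U_0$, and put
$$W=x_0(U_0)^\perp,\qquad K=L_{\mathfrak p}\cap W,\qquad\Omega=\{y\in W:x_0u_0+y\in L_{\mathfrak p}\}.$$
Then $\dim W=n-m+1\ge5$, and we are in the situation of §4. The extensions of $x_0$ that map $M_{\mathfrak p}$ into $L_{\mathfrak p}$ are the maps
$$x_y(v_0+tf)=x_0v_0+ty\qquad(v_0\in U_0,\ t\in E),$$
with $y\in Z\cap\Omega$.

The conditional distribution of $y$ is $\sigma|_\Omega/\sigma(\Omega)$. This is Fubini's theorem for the quotient measure $\nu_{\mathfrak p}$. Given $x_0$, the linear Gram equations for $xe_m$ give Haar measure on $x_0u_0+W$, and the remaining equation $Q(y)=c$ gives $\sigma$.

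Put $\psi_{x_0}(v)=\mathbf 1_Y(v)\,\mathbb P(xv\in L_{\mathfrak p}\mid x_0)$. The function $\phi_{\mathfrak p}\mathbf 1_Y$ is an average of the functions $\psi_{x_0}$. By convexity of the norm, it suffices to bound $\|\psi_{x_0}\|_*$ uniformly in $x_0$.

**The conditional probabilities.** For each $v$ with $\psi_{x_0}(v)>0$, choose $y_v\in Z\cap\Omega$ with $x_{y_v}v\in L_{\mathfrak p}$. We have $x_yv-x_{y_v}v=\lambda(v)(y-y_v)$. So $x_yv\in L_{\mathfrak p}$ if and only if $y\in y_v+\varpi^kK$, and therefore
$$\psi_{x_0}(v)=\pi(y_v).$$

Since $L$ is integral, $\lambda(v)(y_v,K)=(x_{y_v}v,K)\subset\mathfrak o$. Thus $y_v\in S$. For the same reason $(v,M_{\mathfrak p})\subset\mathfrak o$.

For two such vectors $v,v'$ we also have $(x_{y_v}v,\,x_{y_{v'}}v')\in\mathfrak o$. Expanding this inner product gives the key congruence
$$(v,v')\equiv\lambda(v)\lambda(v')\big(c-(y_v,y_{v'})\big)\pmod{\mathfrak o}.\tag{10}$$

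**The majorant.** For each part $S'$ in Lemma 7, let $\Lambda(S')$ be the lattice generated by $M_{\mathfrak p}$ and the vectors $v$ with $y_v\in S'$. It is generated by $e_1,\dots,e_m$ and finitely many of these $v$. Scale each of the latter by a unit so that its last coordinate is $\varpi^{-k}$. By (10), the Gram matrix of these generators is congruent modulo $\mathfrak o$ to a matrix (5) bordered by zeros. Hence
$$\Delta(\Lambda(S'))\le\Delta_k(S').$$

Put $\pi(S')=\sup_{y\in S'}\pi(y)$. Then $\psi_{x_0}\le\sum_{S'}\pi(S')\mathbf 1_{\Lambda(S')}$. Applying Lemma 7 and then Lemma 6, we obtain
$$\|\psi_{x_0}\|_*\le\sum_{S'}\pi(S')\Delta_k(S')^{\theta/2}\ll\sum_{S'}\pi(S')^{1-\theta}\ll(k+1)^nq^{-k/(2N)}.\qquad∎$$

## 6. Proof of Theorem 4

For $v\in U$, let $\phi(v)=\sum_{P\ni v}\omega(P)$. Apply (1) and (2) to $M$ and to $M+\mathcal Ov$. This gives
$$\phi(v)=\frac{r(M+\mathcal Ov,\operatorname{gen}L)}{r(M,\operatorname{gen}L)}=\prod_{\mathfrak p}\phi_{\mathfrak p}(v).$$

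Let $\mathcal V$ be the set of $v\in U$ with $0<\|v\|^2\le T$ and $\phi(v)>0$. For $v\in\mathcal V$ the lattice $M+\mathcal Ov$ is integral, so $\|v\|^2\in\mathbb Z$. Clearly
$$\sum_{\mu(P)\le T}\omega(P)\le\sum_{v\in\mathcal V}\phi(v).$$
Fix $\varepsilon=1/(40N)$.

**Vectors of a given order.** First consider the $v\in\mathcal V$ whose image in $U/M$ has a given annihilator $\mathfrak d=\prod\mathfrak p^{k_{\mathfrak p}}$. Multiply together the majorants of Proposition 8 for the primes $\mathfrak p\mid\mathfrak d$, and take $\Lambda_{\mathfrak p}=M_{\mathfrak p}$ at all other primes. We obtain numbers $c_\Lambda\ge0$, indexed by global lattices $\Lambda$, such that $\phi(v)\le\sum_{\Lambda\ni v}c_\Lambda$ for these $v$, and
$$\sum_\Lambda c_\Lambda\Delta(\Lambda)^{\theta/2}\le\prod_{\mathfrak p\mid\mathfrak d}C_1(k_{\mathfrak p}+1)^n(\operatorname{Nm}\mathfrak p)^{-k_{\mathfrak p}/(2N)}\ll(\operatorname{Nm}\mathfrak d)^{-1/(2N)+\varepsilon}.$$
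Here $C_1=C_1(n,F)$, and the last step is the divisor bound. By Lemma 5, the sum of $\phi(v)$ over these $v$ is
$$\ll T^{(N+1)/2}(\operatorname{Nm}\mathfrak d)^{-1/(2N)+\varepsilon}.$$

Let $\ell(v)$ be the order of $v$ in the additive group $U/M$. If $\ell(v)=\ell$, then $\mathfrak d\cap\mathbb Z=\ell\mathbb Z$. Thus $\operatorname{Nm}\mathfrak d\ge\ell$, and $\mathfrak d$ is one of the $O(\ell^\varepsilon)$ divisors of $\ell\mathcal O$. Hence
$$\sum_{v\in\mathcal V,\ \ell(v)=\ell}\phi(v)\ll T^{(N+1)/2}\ell^{-1/(2N)+2\varepsilon}.\tag{11}$$

**Few orders occur.** We claim that for all $H\ge1$,
$$\#\{\ell(v):\ v\in\mathcal V,\ \ell(v)\le H\}\ll(H^2T)^\varepsilon.\tag{12}$$
This step is what makes the result independent of the higher successive minima of $M$.

Let $M_H$ be the intersection of $M$ with the $\mathbb Q$-span of $\{z\in M:\|z\|^2\le H^2T\}$. Its Gram determinant for the trace form is a positive integer, taken to be $1$ if $M_H=0$. By Hadamard's inequality this determinant is at most $(H^2T)^N$.

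Suppose that $v\in\mathcal V$ has order $\ell\le H$. Then $\ell v\in M_H$. So $M_H+\mathbb Zv$ is an integral $\mathbb Z$-lattice containing $M_H$ with index $\ell$. It follows that $\ell^2\mid\det M_H$, and the divisor bound gives (12).

**Summation.** For $v\in\mathcal V$, the vector $\ell(v)v$ is a nonzero element of $M$. Hence
$$\ell(v)\ge\ell_0:=\max\big(1,\sqrt{\mu(M)/T}\big).$$
Sum (11) over the ranges $2^j\ell_0\le\ell<2^{j+1}\ell_0$ for $j\ge0$, using (12) in each range. This gives
$$\sum_{v\in\mathcal V}\phi(v)\ll T^{(N+1)/2+\varepsilon}\,\ell_0^{-1/(2N)+4\varepsilon}\le T^{(N+1)/2+\varepsilon}\Big(\frac T{\mu(M)}\Big)^{1/(5N)}.$$
The right side is at most $T^{N+1}\mu(M)^{-1/(5N)}$. This proves Theorem 4, and with it Theorem 1. ∎

## 7. Sharpness and sums of squares

*Proof of Corollary 2.* For $n\ge m+4$, apply Theorem 1. The failure for $n=m+3$ is due to Kitaoka [K1]. For completeness we give examples covering $n-m=1,2,3$.

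Let $J$ be one of the diagonal lattices $\langle4,25\rangle$, $\langle4,25,3\rangle$, $\langle4,25,3,3\rangle$, and put
$$L=\langle2\rangle^{\perp(m-1)}\perp J,\qquad M_k=\langle2\cdot4^k\rangle^{\perp(m-1)}\perp\langle9^k\rangle .$$
The form $\langle4,25\rangle$ represents $1$ over every $\mathbb Z_p$. So $M_k$ is locally represented by $L$, and clearly $\min M_k\to\infty$.

Suppose that $M_k$ embeds in $L$, and let $z$ be the image of its last basis vector. Over $\mathbb Z_3$, the images of the other basis vectors span a unimodular lattice isometric to $\langle2\rangle^{\perp(m-1)}$. This lattice splits off orthogonally. By cancellation over $\mathbb Z_3$ [O, §92], its complement is isometric to $J\otimes\mathbb Z_3$.

Since $x^2+y^2$ is anisotropic modulo $3$, every vector of $J\otimes\mathbb Z_3$ whose norm is divisible by $9$ is itself divisible by $3$. Hence $z\in3^kL$, and $L$ represents $1$. This is impossible, because $\min L\ge2$. ∎

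*Proof of Corollary 3.* Every positive definite integral $\mathbb Z$-lattice $M$ of rank $m$ embeds in a positive definite unimodular lattice of rank $m+3$ [CS]. Adding a summand $\langle1\rangle$ gives an odd unimodular lattice of rank $m+4$, which lies in the genus of $\mathbb Z^{m+4}$. So $M$ is locally represented by $\mathbb Z^{m+4}$, and Theorem 1 applies. ∎
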